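\documentclass[12pt]{amsart}
\usepackage{amssymb}
\calclayout

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fii}{\mathfrak i}
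\newcommand{\sw}{\mathsf w}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\cs}{\mathbin{\#}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[$s$-cobordisms with large stabilization distance]{Topological $s$-cobordisms of $4$-manifolds with large stabilization distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
For every $n$ we construct compact, smooth, aspherical $4$-manifolds with boundary which are smoothly $s$-cobordant, but are not homeomorphic after connected sum with $n$ copies of $S^2\times S^2$. Their fundamental groups are free, and the number of stabilizations required grows linearly with the rank. Without asphericity, there are such examples for every finitely presented group with a large free quotient, including the right-angled Artin groups of all large graphs with no $4$-cliques. We also show that no fixed number of stabilizations restores topological surgery.
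\end{abstract}
\maketitle

\section{Introduction}

Freedman \cite{Fr} proved that $h$-cobordisms of simply connected $4$-manifolds are topological products. The same holds for $s$-cobordisms with good fundamental group \cite{FQ,FT}. For other groups, classification theorems usually stop at $s$-cobordism. Hambleton, Kreck and Teichner \cite{HKT} obtained such a classification for geometrically $2$-dimensional groups satisfying assembly conditions. Hambleton and Hildum \cite{HH} treated a class of spin manifolds with groups $\pi$ of dimension three, notably right-angled Artin groups, after connected sum with $b_3(\pi)$ copies of $S^2\times S^2$.

To pass from an $s$-cobordism to a homeomorphism one can stabilize further. By work of Wall \cite{Wall} and Quinn \cite{Qu}, finitely many copies of $S^2\times S^2$ always suffice. However, the number provided by the proof depends on a handle decomposition of the cobordism.

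\begin{question}
Is there an integer $n$ such that any two compact $4$-manifolds which are $s$-cobordant relative to the boundary become homeomorphic after connected sum with $n(S^2\times S^2)$?
\end{question}

We show that there is no such integer. Throughout the paper, $C$ denotes an absolute constant.

\begin{thma}
Let $n\geq 0$, and let $\pi$ be a finitely presented group which maps onto a free group of rank at least $C(n+1)$. There are compact, smooth, spin $4$-manifolds $M_0$ and $M_1$ with fundamental group $\pi$ such that
\begin{enumerate}
\item $M_0$ and $M_1$ are smoothly $s$-cobordant relative to the boundary, and
\item $M_0\cs N$ is not homeomorphic to $M_1\cs N$, for any closed, simply connected, topological $4$-manifold $N$ with $b_2(N)\leq n$.
\end{enumerate}
If $\pi$ is free, then $M_0$ and $M_1$ may be taken to be aspherical.
\end{thma}

The homeomorphisms in (ii) are not subject to any condition on the boundary. Define the \emph{stabilization distance} of two manifolds to be the least number of copies of $S^2\times S^2$ which makes them homeomorphic. For our examples it lies between $n/2$ and $C(n+1)$.

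By Ramsey's theorem, a graph with at least $r^3$ vertices and no $4$-cliques has $r$ pairwise non-adjacent vertices, so its right-angled Artin group maps onto a free group of rank $r$. For each $n$, Theorem A therefore applies to \emph{all but finitely many} of the right-angled Artin groups in \cite[Theorem A]{HH}. It also applies to orientable surface groups of large genus.

The same method gives a result about existence.

\begin{thmb}
For every $n\geq 0$ there is a compact, smooth, spin $4$-manifold $M$ with connected boundary such that
\begin{enumerate}
\item $\pi_1(M)$ is free of rank at most $C(n+1)$, and $\pi_1(\partial M)\to\pi_1(M)$ is onto;
\item $\pi_2(M)$ is a free module, and the equivariant intersection form $s_M$ is hyperbolic;
\item $b_2(M')>n$ for every compact, connected, oriented, topological $4$-manifold $M'$ with $\partial M'=\partial M$ for which $\pi_1(\partial M)\to\pi_1(M')$ is onto and has the same kernel as in \textup{(i)}.
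\end{enumerate}
\end{thmb}

Thus the hyperbolic form $s_M$ cannot be removed by surgery, even after $\lfloor n/2\rfloor$ stabilizations.

Upper bounds for the stabilization distance are known for finite and for polycyclic-by-finite groups \cite{HK,CS}. Bounds up to $s$-cobordism are studied in \cite{Ha}, and the role of stably free modules in \cite{SD}. In the smooth category, Kang \cite{Kang} found contractible manifolds for which one stabilization is not enough, but these are homeomorphic. The recent preprints \cite{O1,O2,O3,O4} of OpenAI disprove the disc embedding conjecture, and the existence and uniqueness conjectures for aspherical $4$-manifolds. Those results concern the unstabilized problems. We know of no earlier $s$-cobordism whose ends were shown to have topological stabilization distance greater than one.

\begin{remark}
The strategy of our obstruction comes from \cite{O1,O2,O3}. From those papers we take the idea of cutting a $4$-manifold along many $3$-manifolds with torus boundary, and of imposing conjugated commutator relations on the pieces. We also follow them in using Chern--Simons potentials with a square-zero boundary parameter, in correcting the restriction maps so that the potential vanishes, and in passing to a finite de Rham complex in positive characteristic. No result of those papers is assumed.

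Three ingredients are new. First, the argument of \cite{O1,O2} needs two subspaces to be complementary, and one copy of $S^2\times S^2$ can destroy this property. We replace it by a divisibility estimate in lattices over $k[[\hbar]]$, in which each stabilization has bounded cost. Secondly, this cost grows with the characteristic, which must therefore be fixed in advance. We construct the potentials directly in characteristic five, using a Hamiltonian Lie algebra in place of $\mathfrak{sl}_2$. Thirdly, we extract an invariant $\tau$ which distinguishes two manifolds with the same boundary.
\end{remark}

\begin{remark}
Our manifolds have non-empty boundary, and the group grows with $n$. We do not settle the Question for closed manifolds, or for a fixed fundamental group.
\end{remark}

The paper is arranged as follows. Section \ref{sec:group} introduces the gauge group, and Section \ref{sec:lattice} develops the lattices. In Section \ref{sec:potential} we attach a potential to a $3$-manifold with torus boundary. Section \ref{sec:sigma} constructs the boundary $\Sigma$ of our examples. In Section \ref{sec:sides} we study the two pieces into which a filling of $\Sigma$ can be cut, and prove the main estimate. The invariant $\tau$ is defined in Section \ref{sec:tau}. In Section \ref{sec:main} we build the $s$-cobordisms, prove our main result, Theorem \ref{thm:main}, and deduce Theorems A and B. A counting lemma is left to the Appendix.

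\section{The Hamiltonian group in characteristic five}\label{sec:group}

Let $k=\mathbb F_5$. A \emph{test algebra} is a finite-dimensional commutative local $k$-algebra, with residue field $k$, in which $x^5=0$ for every $x$ in the maximal ideal. We write $\fm$ for the maximal ideal of the algebra under discussion. For a vector space $V$ with linear coordinates $x_1,\dots,x_d$, put
\[ \cO(V)=k[x_1,\dots,x_d]/(x_1^5,\dots,x_d^5). \]
A homomorphism from $\cO(V)$ to a test algebra is given by an arbitrary $d$-tuple in $\fm$. A \emph{parameter ring} is a finite tensor product of algebras $k[t]/(t^2)$ and $k[t]/(t^5)$.

Give $k[x,y]/(x^5,y^5)$ the Poisson bracket $[f,f']=f_xf'_y-f_yf'_x$. Let $\fg$ be the subalgebra of elements with zero coefficient of $x^4y^4$, modulo constants. This is the Hamiltonian algebra $H(2;\underline 1)^{(2)}$. It is a restricted, absolutely simple Lie algebra of dimension $23$ (see \cite[Chapter 4]{SF}). The coefficient of $x^4y^4$ in a product defines a non-singular invariant symmetric form $\la\ ,\ \ra$ on $\fg$.

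The formula $\sw(x^ay^b)=(2-a-b)x^ay^b$ defines a derivation of $\fg$. Since $4-8=1$ in $k$, we have
\begin{equation}\label{eq:weight}
\la \sw u,v\ra+\la u,\sw v\ra=\la u,v\ra .
\end{equation}
This identity is the reason for our choice of $\fg$. We fix the element $\zeta=xy$, which satisfies $\sw\zeta=0$.

Let $G\subset GL(\fg)$ be the group scheme of height one with Lie algebra $\ad\fg\cong\fg$. Its coordinate ring $\cO(G)$ is isomorphic to $\cO(\fg)$, and its tensor category of representations is that of restricted $\fg$-modules \cite[II, \S 7]{DG}. In particular, $G$ preserves the bracket and the form. For a test algebra $R$, every element of $G(R)$ is congruent to $1$ modulo $\fm$, and $G(R)\to G(R/\fj)$ is onto for each proper ideal $\fj$. If $\fj^2=0$, the kernel is $1+\ad(\fg\otimes\fj)$.

The class of $\sw$ in $\End(\fg)/\ad\fg$ is killed by $\fg$, and hence fixed by $G$. We may therefore define $\theta\colon G(R)\to\fg\otimes R$ by
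\[ \ad\theta(\gamma)=\sw-\gamma\sw\gamma^{-1}. \]
Direct calculation gives
\begin{equation}\label{eq:theta}
\theta(\gamma\gamma')=\theta(\gamma)+\gamma\theta(\gamma'),\qquad
\theta(1+\ad\kappa)=\sw\kappa\quad(\kappa\in\fg\otimes\fj,\ \fj^2=0).
\end{equation}
If $\partial$ is a derivation of $R$, then $(\partial\gamma)\gamma^{-1}=\ad z$ for some $z\in\fg\otimes R$, and
\begin{equation}\label{eq:dtheta}
\partial\theta(\gamma)=\sw z+[z,\theta(\gamma)].
\end{equation}

Now consider the word $\varrho=[[x_1,x_2],[x_3,x_4]]$. Given further letters $l_1,\dots,l_{n_0}$, let $\cW$ be the finite set of words
\[ \varrho(c_1x_1c_1^{-1},\dots,c_4x_4c_4^{-1}), \]
where each $c_i$ is obtained from $l_1l_2\cdots l_{n_0}$ by deleting any set of letters. Let $\fn\subset\cO(G^4)$ be the product of the maximal ideals of the four factors.

\begin{lemma}\label{lem:words}
For some $n_0$ there is a non-zero $\sigma\in\cO(G^{n_0})$ such that $\sigma\fn$ lies in the ideal of $\cO(G^{n_0}\times G^4)$ defined by the equations $w=1$, $w\in\cW$.
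\end{lemma}

\begin{proof}
Let $\Psi\subset\cO(G^4)$ be spanned by the matrix entries of $\varrho-1$. Since $\varrho$ becomes trivial when any $x_i=1$, we have $\Psi\subset\fn$. Its image in $\fn/\fm\fn=(\fg^*)^{\otimes4}$ is spanned by the components of $[[\ ,\ ],[\ ,\ ]]$, so it is non-zero. Under conjugation in the four variables separately, $(\fg^*)^{\otimes4}$ is an irreducible $\fg^4$-module. By Nakayama's lemma, the $\fg^4$-module generated by $\Psi$ generates the ideal $\fn$. Choose $n_0$ so that this module is spanned by the elements $v_d\cdots v_1\psi$, where $d\leq n_0$, $\psi\in\Psi$, and each $v_j$ belongs to one summand of $\fg^4$.

Let $\sigma_0\in\cO(G)\cong\cO(\fg)$ be the monomial of top degree. For each $v\in\fg$, a suitable combination $\sigma_v$ of the monomials of the next degree satisfies $\sigma_vf=df_1(v)\sigma_0$ for all $f\in\fm$. Let $T_j$ be the substitution which conjugates by $l_j$ the variable on which $v_j$ acts. Then $\sigma_{v_j}(l_j)(T_j-1)$ acts as $\sigma_0(l_j)v_j$ on functions not involving $l_j$. Consequently
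\[ \sigma_0(l_1)\cdots\sigma_0(l_d)\,v_d\cdots v_1\psi \]
is a multiple of $(T_d-1)\cdots(T_1-1)\psi$. The latter is a combination of entries of the matrices $w-1$, $w\in\cW$. Take $\sigma=\sigma_0(l_1)\cdots\sigma_0(l_{n_0})$.
\end{proof}

We fix $n_0$, $\cW$ and $\sigma$ from now on.

\section{Lattices in truncated de Rham cohomology}\label{sec:lattice}

Let $\Omega(V)=\cO(V)\otimes\ext V^*$ be the de Rham complex of $\cO(V)$. Its cohomology is the exterior algebra on the classes $[x_i^4dx_i]$, and we identify it with $\ext V^*$. The coefficient of $\prod x_i^4dx_i$ is a functional $\int$ which kills exact forms, and $\int\omega\wedge\omega'$ is a perfect pairing on $\Omega(V)$. When we tensor with a parameter ring $R$, the differential is $R$-linear.

An $R$-algebra map $g^*\colon\cO(V)\otimes R\to\cO(V')\otimes R$ has a \emph{linear part} $V'\to V$, obtained by setting the parameters to zero and taking the derivative at the origin. The next lemma is a form of Cartier's isomorphism.

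\begin{lemma}\label{lem:cartier}
The map $\ext V^*\otimes R\to\ext V'^*\otimes R$ induced by $g^*$ on cohomology is the one induced by its linear part.
\end{lemma}

\begin{proof}
The class $[f^4df]$ is additive in $f\in\fm$, as one sees by differentiating the integral polynomial $((f+f')^5-f^5-f'^5)/5$. It vanishes on products of two elements of $\fm$, and on elements of $R$.
\end{proof}

For $W\in\fm^2\subset\cO(V)\otimes R$, write $W=\sum u_iv_i$ with $u_i,v_i\in\fm$, and set
\begin{equation}\label{eq:exp}
\exp(W/\hbar)=\prod_i\sum_{j=0}^4\frac{(u_iv_i)^j}{j!\,\hbar^j}.
\end{equation}
This is independent of the expression for $W$. Indeed, suppose first that $R$ has no factors $k[t]/(t^2)$. Since $(uv)^4d(uv)=0$, the product solves $\hbar\,dy=y\,dW$, where for the moment we differentiate in the parameters as well. This equation has only one solution with constant term $1$. In general, lift to such a ring, and observe that a summand $t\cdot tu$ contributes a factor congruent to $1$ modulo $t^2$. It follows that $\exp$ takes sums to products, and commutes with homomorphisms between these algebras.

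\begin{definition}
The \emph{lattice} $\cL(W)\subset\ext V^*\otimes R((\hbar))$ is the set of cohomology classes of closed forms
\[ \exp(W/\hbar)\,\omega,\qquad \omega\in\Omega(V)\otimes R[[\hbar]]. \]
\end{definition}

It is a graded $R[[\hbar]]$-module, and clearly $\cL(W)\wedge\cL(W')\subset\cL(W+W')$.

\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item For $R=k$, the modules $\cL(W)$ and $\cL(-W)$ are dual $k[[\hbar]]$-lattices of full rank under $\int$. The same holds for $R=k[t]/(t^2)$, using the coefficient of $t$ in $\int$.
\item For $R=k$ and $v\in V$, contraction with $v$ maps $\cL(W)$ into $\hbar^{-4}\cL(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The differentials $\hbar d\pm dW\wedge$ make $\Omega(V)\otimes R[[\hbar]]$ into two dual complexes of finitely generated free $k[[\hbar]]$-modules. Their cohomology modules modulo torsion are therefore dual. Multiplication by $\exp(\pm W/\hbar)$ identifies these with $\cL(\pm W)$, and preserves the pairing.

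(ii) Pull back a representative of $c\in\cL(W)$ by the map $(x,s)\mapsto x+sv$, and take the coefficient of $s^4ds$. By Lemma \ref{lem:cartier}, the resulting closed form represents the contraction of $c$. We have $W(x+sv)=W(x)+sy$ with $y\in\fm$, and $\exp(sy/\hbar)$ has a pole of order at most four.
\end{proof}

Suppose now that $R=k[t]/(t^2)$ and $W=f+tb\in\fm^2$, with $f,b\in\cO(V)$. Setting $t=0$ maps $\cL(W)$ onto a graded sublattice $\cL'\subset\cL(f)$ of full rank. Choose a homogeneous basis $\{c_i\}$ of $\cL(f)$ such that $\cL'$ has a basis $\{\hbar^{n_i}c_i\}$. Let $\{c_i^*\}$ be the dual basis of $\cL(-f)$. We say that $c_i$ has \emph{type $A$} if $c_i\in\cL'$, and \emph{type $B$} otherwise.

\begin{lemma}\label{lem:typeB}
If $c_i$ has type $B$, there are homogeneous forms $\omega,\eta\in\Omega(V)[[\hbar]]$ of the same degree such that $\exp(-f/\hbar)\omega$ is exact, $\exp(-f/\hbar)\eta$ is closed and represents $c_i^*$, and $\eta\equiv b\omega\pmod\hbar$.
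\end{lemma}

\begin{proof}
The class $t\hbar^{-1}c_i^*$ pairs integrally with $\cL(W)$, so it belongs to $\cL(-W)$. Represent it by $\exp(-f/\hbar)(1-tb/\hbar)(\omega_0+t\omega_1)$, and put $\omega=-\omega_0$ and $\eta=\hbar\omega_1-b\omega_0$.
\end{proof}

The following result will measure the cost of stabilization. We regard elements of $\ext V$ as functionals on $\ext V^*$.

\begin{proposition}\label{prop:pole}
Let $R$ be a parameter ring, and let $W\in\fm^2\subset\cO(V)\otimes R$ have all its second derivatives along $V$ in $\fm$. Let $g^*\colon\cO(V)\otimes R\to\cO(V')\otimes R$ be an $R$-algebra map. Suppose that $g^*W\in\fr^2$, where $\fr\subset\fm$ is an ideal generated by the elements $g^*(\partial_vW)$, $v\in V$, together with $\Delta$ further elements.

Let $\lambda\in\ext V$ be the image of a generator of $\ext^{\rm top}V'$ under the linear part of $g^*$. Then
\[ \lambda(\cL(W))\subset\hbar^{-4\Delta}R[[\hbar]]. \]
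\end{proposition}

\begin{proof}
Write $\fr=\fv+\fs$, where $\fv$ is generated by the $y_i=g^*(\partial W/\partial x_i)$ and $\fs=(s_1,\dots,s_\Delta)$. Suppose that
\[ g^*W\equiv\sum q_{ij}y_iy_j\pmod{\fm\fs},\qquad q_{ij}\in\fm^d. \]
By hypothesis this holds for $d=0$. Replace $g^*x_i$ by $g^*x_i-\sum_jq_{ij}y_j$. Since the second derivatives of $W$ lie in $\fm$, the $y_j$ have zero linear part, so the linear part of $g^*$ is unchanged. For the same reason, Taylor's formula shows that the $y_i$ change by elements of $\fm\fv$, and that the new $g^*W$ lies in $\fm^{d+1}\fv^2+\fm\fs$. By Nakayama's lemma, the new $y_i$ still generate $\fv$.

As $\fm$ is nilpotent, after finitely many steps we have $g^*W=\sum_{j=1}^\Delta s_ju_j$ with $u_j\in\fm$. By \eqref{eq:exp}, the pole of $\exp(g^*W/\hbar)$ now has order at most $4\Delta$. If $\exp(W/\hbar)\omega$ represents $c$, then Lemma \ref{lem:cartier} gives $\lambda(c)=\int\exp(g^*W/\hbar)\,g^*\omega$, up to a non-zero scalar in $k$.
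\end{proof}

\section{The potential of a $3$-manifold}\label{sec:potential}

We begin with a standard fact of deformation theory (compare \cite{GM}). Let $Z$ be a compact connected manifold and $R$ a parameter ring, with maximal ideal $\fm_R$. Prescribe values in $G(R)$ for finitely many based loops in $Z$. Let $V_Z\subset H^1(Z;\fg)$ consist of the classes vanishing on these loops, and put $\cO=\cO(V_Z)\otimes R$.

\begin{lemma}\label{lem:universal}
On test algebras over $R$, the functor of representations $\pi_1(Z)\to G(-)$ with the prescribed values is represented by a quotient $\cO/\fr$, with $\fr\subset\fm^2+\fm_R\cO$. The universal representation does not lift, with the prescribed values, to $\cO/\fr'$ for any ideal $\fr'\subsetneq\fr$.
\end{lemma}

\begin{proof}
A choice of $d$ generators for $\pi_1(Z)$ represents the functor by a quotient of $\cO(G^d)\otimes R$. Its tangent space relative to $R$ is $V_Z$, and lifting a basis of $V_Z^*$ gives the asserted presentation. A lift would give an $R$-algebra section $\cO/\fr\to\cO/\fr'$. This section is onto on relative cotangent spaces, and hence onto, which is impossible by dimension.
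\end{proof}

A \emph{connection} on $Z$ over a test algebra $\cO$ is a function $a$ from singular $1$-simplices to $G(\cO)$. It is \emph{flat modulo $\fj$} if $h_{012}=a_{01}a_{12}a_{02}^{-1}\equiv1\pmod\fj$ on every singular $2$-simplex. Every representation over $\cO/\fj$ is the holonomy of such a connection. Fix a linear left inverse $\pr$ of $\ad\colon\fg\to\End(\fg)$, and define cochains
\[ \theta_{01}=\theta(a_{01}),\qquad \kappa_{012}=\pr(h_{012}-1),\qquad
(\theta\cup\kappa)_{0123}=\la\theta_{01},a_{01}\kappa_{123}\ra . \]
Thus $\theta$ has coefficients in $\fm$, and the curvature $\kappa$ has coefficients in $\fj$. Other cup products are defined in the same way. For a $1$-cochain $z$, write $(\delta_az)_{012}=z_{01}+a_{01}z_{12}-z_{02}$.

By \eqref{eq:theta}, $\theta$ is a twisted cocycle modulo $\fj$. Associativity of $a_{01}a_{12}a_{23}$ shows that $\kappa$ is a twisted cocycle modulo $\fj^2$. Hence $\theta\cup\kappa$ is an ordinary cocycle with values in $\fj/\fj^2$. Modulo $\fm\fj$, the cocycle $\kappa$ is itself untwisted.

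Let $Y$ be a compact, connected, oriented $3$-manifold whose boundary is a torus, with based coordinate circles $\alpha$ and $\beta$. Choose a fundamental chain $c_Y$ whose boundary is the difference of the two standard triangles of the torus. Their edges $(01,12)$ are $(\alpha,\beta)$ and $(\beta,\alpha)$, so
\begin{equation}\label{eq:boundary}
(z\cup z')(\partial c_Y)=0\quad\text{whenever } z(\alpha)=z'(\alpha)=0.
\end{equation}
The formula $(z\cup y)(c_Y)$ therefore defines a pairing
\begin{equation}\label{eq:PD}
H^1(Y,\alpha;\fg)\times H^2(Y,\alpha;\fg)\to k .
\end{equation}
Here the second group consists of $2$-cocycles modulo the coboundaries $\delta\eta$ with $\eta(\alpha)=0$. These are the first and second cohomology groups of the Dehn filling of $Y$ along $\alpha$. Representing $y$ by a cocycle which vanishes on the solid torus identifies \eqref{eq:PD} with Poincar\'e duality for the filling. In particular, the pairing is perfect.

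We consider connections with $a(\alpha)=1+t\ad\zeta$, where $t^2=0$. For these $\theta(\alpha)=0$. Put
\[ W(a)=(\theta\cup\kappa)(c_Y)\in\fm\fj . \]

\begin{lemma}\label{lem:invariance}
For fixed $t$, the element $W(a)\in\fj/\fj^2$ and the class $[\kappa]\in H^2(Y,\alpha;\fg)\otimes\fj/\fm\fj$ depend only on the based holonomy of $a$ modulo $\fj$.
\end{lemma}

\begin{proof}
Work modulo $\fj^2$. Two connections with the same holonomy are related by two operations. The first is $a_{01}\mapsto u_0a_{01}u_1^{-1}$, where $u=1$ at the base point. This transports $\kappa$ and $\theta$ by $u$, and adds to $\theta$ the twisted coboundary of $-\theta(u)$. The change in $W(a)$ is a boundary term, which vanishes because the base point is the only vertex of $\partial c_Y$. Modulo $\fm\fj$, the curvature is unchanged.

The second is $a\mapsto(1+\ad\eta)a$, where $\eta$ has values in $\fg\otimes\fj$ and $\eta(\alpha)=0$. This adds $\delta_a\eta$ to $\kappa$. It changes $W(a)$ by $-(\theta\cup\eta)(\partial c_Y)$, which is zero by \eqref{eq:boundary}.
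\end{proof}

Apply Lemma \ref{lem:universal} to $Y$, with $R=k[t]/(t^2)$ and the value $1+t\ad\zeta$ on $\alpha$. We obtain $V_Y=H^1(Y,\alpha;\fg)$ and an ideal $\fii\subset\cO(V_Y)\otimes R$. Let $\fii_0\subset\cO(V_Y)$ be its image at $t=0$. Choose a connection $a$, with $a(\alpha)=1+t\ad\zeta$, whose holonomy modulo $\fii$ is universal. We call
\[ W_Y=W(a)=f+tb\in\fm^2 \]
a \emph{potential} for $Y$. As in Joyce's theory \cite{Joyce}, only its class modulo $\fii^2$ is canonical. Define $\chi\in\fm\subset\cO(G)$ by $\chi(\gamma)=\la\theta(\gamma),\gamma\zeta\ra$.

\begin{proposition}\label{prop:gradient}
\begin{enumerate}
\item For $v\in V_Y$ we have $\partial_vW_Y\equiv(v\cup\kappa)(c_Y)\pmod{\fm\fii}$. In particular, the first derivatives of $W_Y$ along $V_Y$ lie in $\fii$, and the second derivatives lie in $\fm$.
\item At $t=0$ we have $b\equiv\pm\chi(a(\beta))\pmod{\fii_0}$.
\end{enumerate}
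\end{proposition}

\begin{proof}
(i) Define $z$ by $\ad z=(\partial_va)a^{-1}$. Then $z(\alpha)=0$, and modulo $\fm$ the cochain $z$ is a cocycle representing $v$. Differentiating $h_{012}$ gives $\partial_v\kappa\equiv\delta_az\pmod\fii$. Since $\theta$ has coefficients in $\fm$, formula \eqref{eq:dtheta} gives
\[ \partial_vW_Y\equiv(\sw z\cup\kappa+\theta\cup\delta_az)(c_Y)\pmod{\fm\fii}. \]
The error in the Leibniz rule $\delta(\theta\cup z)=\delta_a\theta\cup z-\theta\cup\delta_az$ involves a factor $\theta$ and a factor $h-1$, so it lies in $\fm\fii$. By \eqref{eq:theta},
\[ (\delta_a\theta)_{012}=\theta(h_{012})+(h_{012}-1)\theta_{02}\equiv\sw\kappa_{012}\pmod{\fm\fii}. \]
Using \eqref{eq:boundary}, we obtain
\[ \partial_vW_Y\equiv(\sw z\cup\kappa+\sw\kappa\cup z)(c_Y)\pmod{\fm\fii}. \]
These are now untwisted cup products of cocycles. The difference $\sw\kappa\cup z-z\cup\sw\kappa$ is the coboundary of the cochain $\la z_{02},\sw\kappa_{012}\ra$. On $\partial c_Y$ this cochain takes the value $\la z(\beta),\sw\kappa(\partial c_Y)\ra$, which is zero since $\kappa$ is a cocycle. The formula now follows from \eqref{eq:weight}. The last assertion holds because $\partial_v\fii\subset\fm$.

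(ii) Repeat the calculation modulo $\fii_0$, using the derivative with respect to $t$ at $t=0$. The terms containing $\kappa$ or $\delta_a\theta$ vanish, while now $z(\alpha)=\zeta$. What remains is
\[ b\equiv-(\theta\cup z)(\partial c_Y)=\pm\la\theta(a(\beta)),a(\beta)\zeta\ra. \qedhere \]
\end{proof}

\begin{example}\label{ex:solid}
Let $Y$ be a solid torus. If $\beta$ bounds a disc, then $V_Y=0$ and $W_Y=0$, so the only basis element has type $A$. If $\alpha$ bounds a disc, then $V_Y=\fg$ and $\fii_0=0$. Thus $f=0$, and $b=\pm\chi$ has non-zero linear part $\pm\la\,\cdot\,,\zeta\ra$. The equation $db+\hbar\,d\omega_1=0$ has no solution in $\cO(V_Y)[[\hbar]]$, so $1\notin\cL'$. In this case the basis element of degree zero has type $B$.
\end{example}

\section{The $3$-manifold $\Sigma$}\label{sec:sigma}

Let $E$ be a set with $2m$ elements, and let $\cQ$ be a family of $4$-element subsets of $E$, each with a chosen order. For $S\subset E$, let $\nu(S)$ be the largest integer $s$ such that $S$ contains $2s$ pairwise disjoint members of $\cQ$.

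Take an unlink in $S^3$ consisting of a component $U_e$ for each $e\in E$, and an \emph{auxiliary} sublink $U_*$ with $n_0$ components for each $q\in\cQ$. Choose based meridians $x_e$ and $l_{q,1},\dots,l_{q,n_0}$ which freely generate the link group. We call the $l_{q,i}$ the \emph{auxiliary loops}.

Consider the pure braid with four straight strands, and a fifth which travels around them along the word $\varrho$. Closing up the fifth strand gives a knot in a ball, in the complement of four trivial arcs. If any one of the arcs is erased, the braid becomes trivial. The knot then bounds a disc in the ball which misses the other three arcs.

For each $q=(e_1,\dots,e_4)\in\cQ$ and $w\in\cW$, embed a copy of this ball in $S^3$ so that it meets the unlink in the four arcs, and so that the knot represents
\begin{equation}\label{eq:relation}
w(l_{q,1},\dots,l_{q,n_0};x_{e_1},\dots,x_{e_4}).
\end{equation}
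To do this, thicken four small meridian discs of $U_{e_1},\dots,U_{e_4}$, joined by a tree which follows the conjugating paths. We choose all the balls disjoint, and let $L$ be the union of the knots. Writing $U_S=\bigcup_{e\in S}U_e$, we obtain at once:

\begin{lemma}\label{lem:unlink}
If $S$ contains no member of $\cQ$, then $U_S\cup U_*\cup L$ is an unlink. \qed
\end{lemma}

Let $K$ be obtained from the exterior of $U_E$ by $0$-surgery on $U_*$. Its fundamental group is free on the $x_e$ and the auxiliary loops, and the longitudes of the $U_e$ are null-homotopic. Take two copies $K_A$ and $K_B$, and glue corresponding boundary tori by interchanging meridian and longitude. On the resulting torus $T_e$, let $\alpha_e$ be the meridian from $K_A$, and $\beta_e$ the meridian from $K_B$.

The closed oriented manifold $\Sigma=\Sigma(\cQ)$ is obtained from $K_A\cup K_B$ by $0$-surgery on both copies of $L$. Let $\Theta$ be the graph with two vertices, joined by one edge of length one for each $e\in E$. Collars of the tori give a map $\psi\colon\Sigma\to\Theta$, with $T_e$ the preimage of the midpoint of $e$.

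\begin{definition}
A \emph{filling} is a compact, connected, oriented, topological $4$-manifold $D$ with $\partial D=\Sigma$, such that $\pi_1(\Sigma)\to\pi_1(D)$ is onto, $H_1(\Sigma;\mathbb Z)\to H_1(D;\mathbb Z)$ is an isomorphism, and $\psi$ extends over $D$. A \emph{cut system} in $D$ is a family of disjoint, compact, connected, bicollared $3$-manifolds $Y_e\subset D$, $e\in E$, with $Y_e\cap\Sigma=\partial Y_e=T_e$.
\end{definition}

\begin{lemma}\label{lem:cuts}
Every filling has a cut system, and every cut system separates the filling into two connected pieces. Any two cut systems are joined by a finite sequence in which consecutive systems differ in only one $Y_e$.
\end{lemma}

\begin{proof}
By topological transversality \cite[\S 9.5]{FQ}, an extension of $\psi$ can be made transverse to the midpoints by an arbitrarily small perturbation relative to $\Sigma$. The components of the preimages which contain the $T_e$ form a cut system.

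Each complementary component of a cut system is adjacent to some $Y_e$, so it contains one of the two halves of $\Sigma$. The class in $H^1(D;\mathbb Z/2)$ dual to $\bigcup Y_e$ vanishes on $\Sigma$, and is therefore zero. Hence the two halves lie in different components.

Two cut systems determine two extensions of $\psi$. These are homotopic relative to $\Sigma$, since $\Theta$ is aspherical and $(D,\Sigma)$ is $1$-connected. By subdividing the homotopy and perturbing, we join them by a sequence of transverse maps $\psi_j$, with $\psi_j$ and $\psi_{j+1}$ at distance less than $1/2$. For $e\neq e'$, the cut $Y_e$ of $\psi_j$ is then disjoint from the cut $Y_{e'}$ of $\psi_{j+1}$. So the cuts can be exchanged one at a time.
\end{proof}

\section{The two sides of a cut system}\label{sec:sides}

Fix a filling $D$ and a cut system. Attach $2$-handles to $D$ which undo the surgeries on the two copies of $L$. The result is a manifold $X$ with boundary $K_A\cup K_B$. The cuts divide $X$ into connected pieces $A$ and $B$, with
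\[ \partial A=K_A\cup\bigcup Y_e,\qquad\partial B=K_B\cup\bigcup(-Y_e). \]
The cocores of the handles show that the words \eqref{eq:relation} are trivial in $\pi_1(A)$, with $x_e=\alpha_e$, and in $\pi_1(B)$, with $x_e=\beta_e$.

All linking numbers in $U_E\cup U_*\cup L$ vanish. Hence $H_1(\Sigma;\mathbb Z)$ is free on the meridians of both copies of $U_*\cup L$, together with lifts of a basis of $H_1(\Theta;\mathbb Z)$. The handles kill part of this basis. It follows that $H^1(X;\fg)\cong H^1(\partial X;\fg)$, and that
\[ \Delta:=\dim H^2(X;\fg)=23\,b_2(D). \]
Classes in $H^1(X;\fg)$ vanish on the $\alpha_e$, and take arbitrary values on the auxiliary loops of the two sides. A class which vanishes on all auxiliary loops is a combination of the duals of the $Y_e$, so it restricts to zero on $A$ and $B$.

Put $V_e=H^1(Y_e,\alpha_e;\fg)$ and $V=\bigoplus_eV_e$. For $Z=A$ or $B$, let $V_Z\subset H^1(Z;\fg)$ consist of the classes which vanish on the auxiliary loops and on every $\alpha_e$. For $B$ the second condition is automatic.

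\begin{lemma}\label{lem:MV}
The restriction map $V_A\oplus V_B\to V$ is injective, and its cokernel has dimension at most $\Delta$.
\end{lemma}

\begin{proof}
Consider the Mayer--Vietoris sequence, with coefficients in $\fg$:
\begin{equation}\label{eq:MV}
H^1(X)\to H^1(A)\oplus H^1(B)\to\bigoplus H^1(Y_e)\to H^2(X)\to H^2(A)\oplus H^2(B).
\end{equation}
By the remarks above, the second map becomes injective, with unchanged image, when restricted to classes vanishing on the auxiliary loops. Among these classes the preimage of $V$ is $V_A\oplus V_B$.
\end{proof}

We regard $V_A$ and $V_B$ as subspaces of $V$, and choose generators $\lambda_A,\lambda_B\in\ext V$ of their top exterior powers.

Choose a potential $f_e+tb_e$ for each $Y_e$. Let $Z=A$ or $B$. Let $R$ be a parameter ring which has a factor $\cO(G)$ for each auxiliary loop of $Z$, and prescribe the tautological value on that loop. For each $e$, let $t_e$ be either zero or the generator of its own factor $k[t]/(t^2)$ of $R$. If $Z=A$, prescribe also the value $1+t_e\ad\zeta$ on $\alpha_e$. If $Z=B$, take all $t_e=0$. Put
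\[ W=\sum_e(f_e+t_eb_e)\in\cO(V)\otimes R. \]
Lemma \ref{lem:universal} gives an ideal $\fr\subset\cO=\cO(V_Z)\otimes R$. Restricting the universal representation to the cuts gives a homomorphism $\cO(V)\otimes R\to\cO/\fr$. Lift it to an $R$-algebra map $g^*\colon\cO(V)\otimes R\to\cO$. The linear part of $g^*$ is the inclusion of $V_Z$. For $q\in\cQ$, let $\sigma_q=\sigma(l_{q,1},\dots,l_{q,n_0})\in R$.

\begin{proposition}\label{prop:sides}
\begin{enumerate}
\item $g^*W\in\fr^2$.
\item The ideal $\fr$ is generated by the $g^*(\partial_vW)$, $v\in V$, and $\Delta$ further elements.
\item For $q\in\cQ$, the ideal $\fr$ contains $\sigma_q\prod_{e\in q}t_e$ if $Z=A$, and $\sigma_q\prod_{e\in q}g^*b_e$ if $Z=B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\pi_1(K_Z)$ is free on the chosen meridians, the universal representation restricted to $K_Z$ lifts to $\cO$ with the prescribed values. We may therefore realize the universal representation by a connection $a$ on $Z$ over $\cO$ which is exactly flat on $K_Z$, has the prescribed holonomies, and equals $1$ on the paths used to base the tori. By Lemma \ref{lem:invariance}, we can use $a|_{Y_e}$ to compute the images under $g^*$ of the potential and the curvature class of $Y_e$.

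(i) The cochain $\theta\cup\kappa$ is a cocycle on $Z$ modulo $\fr^2$, so it vanishes on the fundamental cycle of $\partial Z$. It is zero on $K_Z$, and the cuts contribute $\pm g^*W$.

(ii) By Proposition \ref{prop:gradient}(i), the ideal $\fv$ generated by the $g^*(\partial_vW)$ lies in $\fr$. By Nakayama's lemma, it suffices to show that the space of linear functionals $\mu$ on $\fr/(\fm\fr+\fv)$ has dimension at most $\Delta$. Each $\mu$ gives a $\fg$-valued $2$-cocycle $y_\mu=\mu(\kappa)$ on $Z$, vanishing on $K_Z$. By Proposition \ref{prop:gradient}(i) and the duality \eqref{eq:PD},
\[ y_\mu|_{Y_e}=\delta\eta_e\quad\text{with}\quad\eta_e(\alpha_e)=0 . \]

We first note that $\mu=0$ if $y_\mu=\delta\eta$ for a cochain $\eta$ which vanishes on the prescribed loops. Otherwise, let $\fr'\subsetneq\fr$ be the kernel of $\mu$, and choose $r\in\fr$ with $\mu(r)=1$. Then $(1-r\ad\eta)a$ is flat modulo $\fr'$ and has the prescribed holonomies, contrary to Lemma \ref{lem:universal}. Vanishing on the auxiliary loops can always be arranged by subtracting a cocycle on $X$, and this does not affect the values on the $\alpha_e$.

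Let $\Delta_1$ and $\Delta_2$ be the rank and nullity of the last map in \eqref{eq:MV}, so that $\Delta_1+\Delta_2=\Delta$. The class $[y_\mu]\in H^2(Z;\fg)$ vanishes on all the cuts. By Mayer--Vietoris it lies in a subspace of dimension at most $\Delta_1$. For $Z=B$ the map $\mu\mapsto[y_\mu]$ is injective, and we are done.

For $Z=A$, consider the functionals with $y_\mu=\delta\eta$, and choose $\eta$ and $\eta_e$ linearly in $\mu$. The cocycles $\eta|_{Y_e}-\eta_e$ give an element of the cokernel of the second map in \eqref{eq:MV}, which has dimension $\Delta_2$. If this element is zero, they are cohomologous to the restrictions of $z_A+z_B$, for cocycles $z_A$ on $A$ and $z_B$ on $B$. Since $z_B(\alpha_e)=0$, the cochain $\eta-z_A$ vanishes on every $\alpha_e$. Hence $\mu=0$, as required.

(iii) Apply Lemma \ref{lem:words} to the universal representation. For $A$, use in each of the four variables a function in $\fm\subset\cO(G)$ whose value at $1+t\ad\zeta$ is $t$. For $B$, use $\chi$ and Proposition \ref{prop:gradient}(ii).
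\end{proof}

For each $e$, choose a basis of $\cL(f_e)$ as in Section \ref{sec:lattice}. Products of one basis element from each edge form a basis $\{c_{\mathbf i}\}$ of $\ext V^*((\hbar))$. Let $c_{\mathbf i}^*$ be the product of the corresponding dual elements. Let $S(\mathbf i)\subset E$ be the set of edges at which the factor of $c_{\mathbf i}$ has type $A$. Here is the main estimate.

\begin{proposition}\label{prop:estimate}
If $S=S(\mathbf i)$, then
\[ \lambda_A(c_{\mathbf i})\in\hbar^{\nu(S)-4\Delta}k[[\hbar]]\qquad\text{and}\qquad
\lambda_B(c^*_{\mathbf i})\in\hbar^{\nu(E\setminus S)-4\Delta}k[[\hbar]]. \]
\end{proposition}

\begin{proof}
For $A$, put $s=\nu(S)$ and choose disjoint $q_1,\dots,q_{2s}\in\cQ$ inside $S$. For $B$, do the same with $E\setminus S$. Set $Q_j=q_{2j-1}\cup q_{2j}$ and $\sigma_j=\sigma_{q_{2j-1}}\sigma_{q_{2j}}$. The product $\sigma_1\cdots\sigma_s$ is non-zero, since its factors involve disjoint sets of variables. Include in $R$ further parameters $\varepsilon_1,\dots,\varepsilon_s$ of square zero. A subscript $Q_j$ on $t$, $b$, $\omega$ or $\eta$ will denote the product over $e\in Q_j$.

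For $A$, take $t_e\neq0$ exactly when $e\in\bigcup Q_j$. By Proposition \ref{prop:sides}(iii) we have $\sigma_jt_{Q_j}\in\fr^2$, so Proposition \ref{prop:pole} applies to
\[ W'=W+\sum_j\varepsilon_j\sigma_jt_{Q_j}. \]
By the definition of type $A$, some $\tilde c\in\cL(W)$, involving only the parameters $t_e$, reduces to $c_{\mathbf i}$ when they are set to zero. Then
\[ \tilde c\,\prod_j(1+\varepsilon_j\sigma_jt_{Q_j}/\hbar)\in\cL(W'). \]
Its coefficient of $\varepsilon_1\cdots\varepsilon_s$ is $\hbar^{-s}c_{\mathbf i}\prod_j\sigma_jt_{Q_j}$. Applying $\lambda_A$ gives the first estimate.

For $B$, put
\[ W'=-W+\sum_j\varepsilon_j\sigma_jb_{Q_j}. \]
Each $\sigma_jb_{Q_j}$ is a product of two functions which $g^*$ carries into $\fr$. Hence $g^*W'\in\fr^2$, and $g^*(\partial_vW')\equiv-g^*(\partial_vW)$ modulo $\fm\fr$. So Proposition \ref{prop:pole} applies again. For $e\in Q_j$, take the forms $\omega_e$ and $\eta_e$ of Lemma \ref{lem:typeB}, and write $F_j=\sum_{e\in Q_j}f_e$. The form
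\[ \exp(-F_j/\hbar)\bigl(\omega_{Q_j}+\varepsilon_j\sigma_j\eta_{Q_j}/\hbar\bigr) \]
is closed. Its class is $\varepsilon_j\sigma_j/\hbar$ times the product of the factors of $c^*_{\mathbf i}$ over $Q_j$. It can also be written as
\[ \exp\bigl((-F_j+\varepsilon_j\sigma_jb_{Q_j})/\hbar\bigr)
\Bigl(\omega_{Q_j}+\varepsilon_j\sigma_j\,\frac{\eta_{Q_j}-b_{Q_j}\omega_{Q_j}}{\hbar}\Bigr), \]
and the second factor has no pole. Multiplying these forms together with representatives of the remaining factors of $c^*_{\mathbf i}$, we find that $\hbar^{-s}c^*_{\mathbf i}\prod_j\varepsilon_j\sigma_j\in\cL(W')$. Applying $\lambda_B$ gives the second estimate.
\end{proof}

\section{The invariant $\tau$}\label{sec:tau}

For $x\in\ext V((\hbar))$, let $\{x\}\in k((\hbar))$ be its coefficient in top degree. The wedge pairings on $\ext V$ and $\ext V^*$ are dual, up to signs which depend only on the degrees in the $V_e$. Thus
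\begin{equation}\label{eq:expand}
\{x\wedge y\}=\sum_{\mathbf i}\pm\,x(c_{\mathbf i})\,y(c_{\mathbf i}^*).
\end{equation}
For $S\subset E$, let $P_S$ be the projection of $\ext V((\hbar))$ which keeps the coordinates $x(c_{\mathbf i})$ with $S(\mathbf i)=S$ and sets the others to zero. It is a tensor product of degree-preserving projections on the spaces $\ext V_e((\hbar))$, and $\sum_SP_S=1$. We call $S$ \emph{negligible} if
\[ \nu(S)+\nu(E\setminus S)>13\Delta=299\,b_2(D). \]

\begin{lemma}\label{lem:negligible}
Let $S$ be negligible. Suppose that $x$ is obtained from $P_S\lambda_A$ by applying, in any order, projections $P_{S'}$ and at most $\Delta$ exterior multiplications by vectors of $V$. Then $\{x\wedge\lambda_B\}\in\hbar k[[\hbar]]$.
\end{lemma}

\begin{proof}
We may assume that each vector lies in a single $V_e$. Multiplication by it is dual to a contraction in the factor $e$. By Lemma \ref{lem:lattice}(ii) and Proposition \ref{prop:estimate}, all coordinates $x(c_{\mathbf i})$ have valuation at least $\nu(S)-8\Delta$. They vanish unless $S(\mathbf i)$ differs from $S$ in at most $\Delta$ places. In that case $\nu(E\setminus S(\mathbf i))\geq\nu(E\setminus S)-\Delta$, so $\lambda_B(c^*_{\mathbf i})$ has valuation at least $\nu(E\setminus S)-5\Delta$. Now apply \eqref{eq:expand}.
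\end{proof}

Let $d\leq\Delta$ be the codimension of $V_A\oplus V_B$ in $V$. There exists $\xi\in\ext^dV$ with
\begin{equation}\label{eq:xi}
\{\xi\wedge\lambda_A\wedge\lambda_B\}=1 .
\end{equation}
Expanding $\lambda_A=\sum P_S\lambda_A$ gives our first conclusion.

\begin{corollary}\label{cor:existence}
For any filling, some subset of $E$ is not negligible. \qed
\end{corollary}

For the rest of this section, write $E=I\sqcup J$ with $|I|=|J|=m$, and put
\[ \varphi(S)=|S\cap I|-|S\cap J|. \]
We assume that
\begin{equation}\label{eq:barrier}
\text{every $S$ with $|\varphi(S)|\leq1$ is negligible.}
\end{equation}
These sets separate the subsets of $E$ into two regions, and we measure the contribution of one region to \eqref{eq:xi}.

\begin{definition}
Let $P=\sum_{\varphi(S)>0}P_S$. For $\xi$ as in \eqref{eq:xi}, set
\[ \tau=\{\xi\wedge P\lambda_A\wedge\lambda_B\}\in k((\hbar))/\hbar k[[\hbar]]. \]
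\end{definition}

\begin{proposition}\label{prop:tau}
Under the assumption \eqref{eq:barrier}, the element $\tau=\tau(D)$ is independent of all choices. Hence it is invariant under homeomorphisms of fillings which are the identity on $\Sigma$.
\end{proposition}

\begin{proof}
We first vary $\xi$. The expression $\{\xi\wedge P\lambda_A\wedge\lambda_B\}$ is $k$-linear in $\xi$, and vanishes if $\xi$ has a factor in $V_B$. Suppose that $\xi$ has a factor $v=\sum v_e\in V_A$. Since $v\wedge\lambda_A=0$,
\[ v\wedge P\lambda_A=\sum_e\bigl(v_e\wedge P\lambda_A-P(v_e\wedge\lambda_A)\bigr). \]
This is a sum of terms $\pm P_{S'}(v_e\wedge P_S\lambda_A)$, where $S$ and $S'$ differ only at $e$, and exactly one of them has $\varphi>0$. Such an $S$ is negligible. By Lemma \ref{lem:negligible}, our expression modulo $\hbar k[[\hbar]]$ therefore factors through the line $\ext^d(V/(V_A\oplus V_B))$. This proves independence of $\xi$, and of the scaling of $\lambda_A$ and $\lambda_B$.

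By Lemma \ref{lem:cuts}, it remains to show that $\tau$ is unchanged when we alter one cut $Y_e$, with its potential and basis, and keep all the others. Write $V=V_e\oplus V'$, where $V'$ is the sum over the other edges. The conditions $\varphi(S)>0$ and $\varphi(S\setminus\{e\})>0$ differ only for negligible sets. We may thus replace $P$ by $1\otimes P'$, where $P'$ is a degree-preserving operator on $\ext V'((\hbar))$ determined by the other cuts.

Consider the linear map
\[ V_A\oplus V_B\to V_e\oplus(V'\oplus V'),\qquad(u,v)\mapsto(u_e+v_e,\,u',\,v'), \]
and let $H$ be the kernel of its first component. Let $X'=A\cup_{Y_e}B$, which is $X$ cut open along the other cuts. Gluing $u$ to $-v$ identifies $H$ with the space of classes in $H^1(X';\fg)$ which vanish on the auxiliary loops and on all the curves $\alpha$ in $K_A$. So $H$ and its map to $V'\oplus V'$ do not depend on $Y_e$. Let $\lambda_H\in\ext V'\otimes\ext V'$ be the image of a generator of $\ext^{\rm top}H$.

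Choose $\xi$ proportional to $\xi'\wedge\xi_e$, as follows. The factor $\xi_e$ is the product of a basis for a complement to the image of $V_A\oplus V_B$ in $V_e$. The factor $\xi'$ is the product of a basis for a complement to the image of the injection $H\to V'$, $(u,v)\mapsto u'+v'$. We can choose $\xi'$ independently of $Y_e$.

Take the image of $\lambda_A\otimes\lambda_B$ in $\ext V_e\otimes\ext V'\otimes\ext V'$, and multiply by $\xi_e$. Only the component of top degree in $V_e$ contributes to $\tau$ or to \eqref{eq:xi}. By extending a basis of $H$ to one of $V_A\oplus V_B$, we see that this component is a generator of $\ext^{\rm top}V_e$ tensored with $\lambda_H$. If $\operatorname{mult}$ denotes exterior multiplication $\ext V'\otimes\ext V'\to\ext V'$, it follows that
\[ \tau=\frac{\{\xi'\wedge\operatorname{mult}((P'\otimes1)\lambda_H)\}}{\{\xi'\wedge\operatorname{mult}(\lambda_H)\}}, \]
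where the top coefficients are now taken in $\ext V'$. This does not involve $Y_e$.
\end{proof}

\section{$s$-cobordisms with large stabilization distance}\label{sec:main}

We now construct the fillings. For $S$ as in Lemma \ref{lem:unlink}, let $Z_S$ be the $1$-handlebody obtained by placing dots on the unlink $U_S\cup U_*\cup L$. Its boundary is the union of one half of $\Sigma$ with $2m$ solid tori. The solid torus at $e$ kills the longitude of $U_e$ if $e\in S$, and the meridian otherwise. We use primes for the copies on the side of $K_B$.

Form a smooth manifold $D_*$ from $Z_\emptyset\sqcup Z'_\emptyset$ by adding a copy of $D^2\times D^2$ for each $e$. Glue $S^1\times D^2$ to a neighbourhood of $U_e$, and $D^2\times S^1$ to a neighbourhood of $U'_e$, both with framing zero. Then $\partial D_*=\Sigma$. By Lemma \ref{lem:unlink}, each $U_e$ bounds a disc in $Z_\emptyset$. Together with $D^2\times0$ this gives a sphere $u_e$, whose homotopy class is independent of the disc because $Z_\emptyset$ is aspherical. Similarly $0\times D^2$ gives a sphere $u'_e$.

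Let $\Theta^+$ be the graph obtained from $\Theta$ by attaching, at each vertex, a loop for every component of $U_*\cup L$.

\begin{lemma}\label{lem:middle}
The manifold $D_*$ is a spin filling with fundamental group $\pi_1(\Theta^+)$. The spheres $u_e$ and $u'_e$, suitably based and oriented, form a hyperbolic basis of $\pi_2(D_*)$.
\end{lemma}

\begin{proof}
Each $D^2\times D^2$ has the homotopical effect of two $2$-cells, attached along null-homotopic circles and joined at their centres. Thus $D_*$ is homotopy equivalent to the wedge of $\Theta^+$ with the $4m$ spheres. The generators of $\pi_1(\Theta^+)$ come from $\Sigma$, and give the basis of $H_1(\Sigma;\mathbb Z)$ described in Section \ref{sec:sides}. The projection to $\Theta$ extends $\psi$ up to homotopy, so $D_*$ is a filling.

By Lemma \ref{lem:unlink}, any two of the $u_e$ can be represented by disjoint embedded spheres with trivial normal bundles. The same holds for the $u'_e$. Finally, $u_e$ meets $u'_{e'}$ transversely in one point if $e=e'$, and misses it otherwise. The ordinary intersection form is even and $H_1$ is torsion-free, so $D_*$ is spin.
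\end{proof}

Call $\cQ$ \emph{balanced} if each of its members has two elements in $I$ and two in $J$. In this case we define
\[ D_0=Z_I\cup Z'_J,\qquad D_1=Z_J\cup Z'_I, \]
gluing along the $2m$ solid tori. The gluings make sense because meridians and longitudes are interchanged along each $T_e$.

\begin{lemma}\label{lem:scob}
If $\cQ$ is balanced, then $D_0$ and $D_1$ are fillings homotopy equivalent to $\Theta^+$. They are smoothly $s$-cobordant relative to $\Sigma$, and become diffeomorphic relative to $\Sigma$ after $2m$ stabilizations.
\end{lemma}

\begin{proof}
For $e\in I$, the core of the solid torus in $D_0$ is the free generator $\alpha_e$ of $\pi_1(Z_I)$. On the other side it is $U'_e$, which is null-homotopic in $Z'_J$ by Lemma \ref{lem:unlink} applied to $J\cup\{e\}$. Up to homotopy, this gluing cancels the generator $\alpha_e$ and adds an edge between the two sides. The case $e\in J$ is symmetric. Hence $D_0\simeq\Theta^+$, compatibly with the generators coming from $\Sigma$, and $D_0$ is a filling. The same argument applies to $D_1$.

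In $D_*$, regard the copy of $D^2\times D^2$ at $e$ as a $2$-handle on $Z_\emptyset$ if $e\in I$, and on $Z'_\emptyset$ if $e\in J$. By Lemma \ref{lem:unlink}, the spheres $u_i$ ($i\in I$) and $u'_j$ ($j\in J$) are disjointly embedded with trivial normal bundles. Surgery on them replaces the zero framings by dots, and so yields $D_0$. In the same way, surgery on the $u_j$ and $u'_i$ yields $D_1$.

The union of the two traces is a cobordism from $D_0$ to $D_1$, with $2m$ handles of index two and $2m$ of index three. Its fundamental group is $\pi_1(D_*)$, and both ends induce isomorphisms. Its relative chain complex is given by the intersection matrix of the two families of spheres. By Lemma \ref{lem:middle} this is a permutation matrix, so we have an $s$-cobordism. Seen from either end, the $2$-handles are attached along null-homotopic circles. Since $D_*$ is spin, it is diffeomorphic relative to $\Sigma$ to $D_i\cs2m(S^2\times S^2)$ for $i=0,1$.
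\end{proof}

\begin{theorem}\label{thm:main}
Let $n\geq0$ and $m=16(299n+1)$.
\begin{enumerate}
\item There is a balanced family $\cQ$, with $|\cQ|\leq800m$, with the following property. For any closed, simply connected $N$ with $b_2(N)\leq n$, there is no homeomorphism $D_0\cs N\to D_1\cs N$ which is the identity on $\Sigma$.
\item There is a family $\cQ$, with $|\cQ|\leq800m$, such that every filling $D$ of $\Sigma(\cQ)$ has $b_2(D)>n$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Take $\cQ$ from Lemma \ref{lem:random}(i). If $|\varphi(S)|\leq1$, then either $S$ or its complement has at least $m/2$ elements in each of $I$ and $J$. Hence
\[ \nu(S)+\nu(E\setminus S)\geq m/16>299n . \]
So \eqref{eq:barrier} holds for the fillings $D_i\cs N$, and their invariants $\tau$ are defined.

In $D_0\cs N$ use the solid tori as a cut system. The group $\pi_1(A)$ is generated by the auxiliary loops and the $\alpha_i$, $i\in I$. Therefore $V_A=0$, and $\lambda_A=1\in\ext^0V$. The cut $Y_e$ kills $\beta_e$ for $e\in I$, and $\alpha_e$ for $e\in J$. By Example \ref{ex:solid} we have $\lambda_A=P_I\lambda_A$, and so $P\lambda_A=\lambda_A$. In $D_1\cs N$ the same reasoning gives $\lambda_A=P_J\lambda_A$, and $P\lambda_A=0$. Thus
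\[ \tau(D_0\cs N)=1,\qquad\tau(D_1\cs N)=0, \]
and Proposition \ref{prop:tau} completes the proof.

(ii) Take $\cQ$ from Lemma \ref{lem:random}(ii). For every $S$, either $S$ or its complement has at least $m$ elements. If $b_2(D)\leq n$, then every $S$ is negligible, contrary to Corollary \ref{cor:existence}.
\end{proof}

In both cases $\pi_1(\Theta^+)$ has rank $2m-1+2|\cQ|(n_0+|\cW|)$. We choose the constant $C$ so that this rank is at most $C(n+1)$ for all $n$.

To deduce Theorem A, we must change the fundamental group and remove the boundary condition. Call a cobordism $\mathcal V$ from $\Sigma$ to $\Sigma'$ \emph{invertible} if $\mathcal V\cup_{\Sigma'}\mathcal V'\cong\Sigma\times[0,1]$, relative to $\Sigma$, for some cobordism $\mathcal V'$. The conclusion of Theorem \ref{thm:main}(i) passes from the $D_i$ to the $D_i\cup\mathcal V$, since a homeomorphism fixing $\Sigma'$ extends by the identity over $\mathcal V'$. We will use the following construction.

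\begin{proposition}[{Akbulut--Ruberman \cite[\S\S 2--3]{AR}}]\label{prop:AR}
For every closed, connected, oriented $3$-manifold $\Sigma'$ there is a smooth invertible cobordism $\mathcal V$ from $\Sigma'$ to a $3$-manifold $\Sigma''$, such that $\Sigma'\to\mathcal V$ is a homotopy equivalence, and every self-diffeomorphism of $\Sigma''$ extends to one of $\mathcal V$ which is the identity on $\Sigma'$.
\end{proposition}

\begin{proof}[The proof of Theorem A]
Take $D_0$ and $D_1$ from Theorem \ref{thm:main}(i), and let $F=\pi_1(\Theta^+)$. By hypothesis $\pi$ maps onto $F$, and this map splits. Hence $\pi$ has a finite presentation on a basis of $F$ and further generators $y_j$ lying in the kernel. Every relator is then a product of conjugates of the $y_j^{\pm1}$. If $\pi$ is free, we choose the map and the presentation so that there are no relators.

Add $1$-handles for the $y_j$ to $\Sigma\times[0,1]$, drawn as a dotted unlink. Since $\pi_1(\Sigma)\to F$ is onto, the relators can be represented by band sums of meridians of this unlink which bound disjoint discs in $\Sigma$. Attach $2$-handles along them, with the framings given by those discs. The resulting cobordism $\mathcal V_1$ is invertible: cancelling the $1$-handles by new $2$-handles leaves a $0$-framed unlink, which is cancelled by $3$-handles. Apply Proposition \ref{prop:AR} to the outer boundary of $\mathcal V_1$ to obtain $\mathcal V_2$, and set
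\[ M_i=D_i\cup\mathcal V_1\cup\mathcal V_2 . \]

These manifolds have fundamental group $\pi$, and are homotopy equivalent to graphs if $\pi$ is free. They are spin, since $M_i$ embeds in $D_i$. The $s$-cobordism and the stable diffeomorphism of Lemma \ref{lem:scob} extend trivially over $\mathcal V_1\cup\mathcal V_2$.

Suppose that $M_0\cs N$ and $M_1\cs N$ were homeomorphic, with $b_2(N)\leq n$. After an isotopy, the homeomorphism restricts to a diffeomorphism of the boundary $3$-manifold. By composing with a diffeomorphism supported in $\mathcal V_2$, we may make this restriction the identity. Since $\mathcal V_1\cup\mathcal V_2$ is invertible, this contradicts Theorem \ref{thm:main}(i).
\end{proof}

\begin{proof}[The proof of Theorem B]
Take $\cQ$ from Theorem \ref{thm:main}(ii), and let $M=D_*$. Parts (i) and (ii) follow from Lemma \ref{lem:middle}. If $M'$ is as in (iii), then $H_1(\Sigma;\mathbb Z)\cong H_1(M';\mathbb Z)$, and $\psi$ extends over $M'$ because $\Theta$ is aspherical. So $M'$ is a filling, and $b_2(M')>n$.
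\end{proof}

\section{Appendix: sparse families of quadruples}

We could have used all the available quadruples in Theorem \ref{thm:main}. The following standard random construction keeps the rank of the fundamental group linear in $n$.

\begin{lemma}\label{lem:random}
Let $m$ be a positive multiple of $16$, and let $E=I\sqcup J$ with $|I|=|J|=m$.
\begin{enumerate}
\item There is a balanced family $\cQ$, with $|\cQ|\leq800m$, such that $\nu(S)\geq m/16$ whenever $|S\cap I|\geq m/2$ and $|S\cap J|\geq m/2$.
\item There is a family $\cQ$, with $|\cQ|\leq800m$, such that $\nu(S)\geq m/16$ whenever $|S|\geq m$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), call a set \emph{large} if it has at least $m/4$ elements in each of $I$ and $J$. A random balanced quadruple lies in a given large set with probability at least $\bigl(\binom42/\binom{16}2\bigr)^2=1/400$. In case (ii), call a set large if it has at least $m/2$ elements. A random quadruple lies in such a set with probability at least $\binom84/\binom{32}4>1/520$.

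Choose $800m$ quadruples independently. The probability that some large set contains none of them is at most $4^m\exp(-800m/520)<1$. So there is a family with a member in every large set. If $S$ is as in the statement, it remains large after the removal of at most $m/8$ members of the family. We can therefore choose $m/8$ disjoint members inside $S$, one after another.
\end{proof}

\end{document}
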